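\documentclass[a4paper,12pt,numbers=endperiod,abstract=on]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Asa}{\mathcal{A}_{\mathrm{sa}}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{sp}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\dom}{dom}

\title{\Large Dynamical stability implies the KMS condition\\ without asymptotic abelianness in time}
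\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Haag, Kastler and Trych-Pohlmeyer derived the Kubo-Martin-Schwinger (KMS) condition from stability under inner perturbations of the dynamics. They assumed that commutators decay integrably in time, a hypothesis that is unavailable in the standard interacting models. We show that no assumption on the long-time behavior is needed. A primary stationary state that is invariant under an asymptotically abelian symmetry, such as a spatial translation, is norm stable if and only if it is a KMS state, or a gapped ground or ceiling state that is tracial at zero energy. In all other cases, for generic perturbations and every non-zero coupling, each stationary state of the perturbed dynamics is disjoint from the given one. Without any symmetry, stability and the KMS condition are equivalent for primary states that have arbitrarily soft excitations at infinity. The results cover all translation-invariant quantum spin systems in every dimension. They also yield a general orthogonality catastrophe for gapless ground states, and generic disjointness of the steady states of two interacting reservoirs from their initial state.
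\medskip

\noindent{\footnotesize 2020 \textit{Mathematics Subject Classification}: 46L60, 81T05, 82B10, 82C10}
\end{abstract}

\section{Introduction}

An infinite quantum system usually has many stationary states, and statistical mechanics selects those that satisfy the Kubo-Martin-Schwinger (KMS) condition \cite{HHW67,BR2}. Haag, Kastler \& Trych-Pohlmeyer \cite{HKT74} proposed a mechanical reason for this choice. No Hamiltonian is known exactly, so an equilibrium state $\omega$ should survive a small impurity: if $\lambda h$ is added to the Hamiltonian, where $h$ is an observable, then the new dynamics should have a stationary state that tends to $\omega$ as $\lambda\to0$. This requirement mentions neither entropy nor a heat bath, and the temperature is supposed to emerge from it.

The derivation in \cite{HKT74} was refined in \cite{BK76,HT77} and brought to its standard form by Bratteli, Kishimoto \& Robinson \cite{BKR78} (see \cite[Sec.~5.4.2]{BR2} and \cite[Sec.~V.3]{Haa96}). It assumes that the dynamics $\alpha$ is $L^1$-asymptotically abelian,
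\begin{equation}\label{eq:L1}
\int_\R\|[A,\alpha_t(B)]\|\dd t<\infty
\end{equation}
for $A,B$ in a dense $^*$-subalgebra. Stability then leads to $\int\omega([A,\alpha_t(B)])\dd t=0$, and a primary stationary state with this property is a KMS, ground or ceiling state.

Condition \eqref{eq:L1} is the weak point of the theory. It holds for the even observables of the free Fermi gas. It fails as soon as there is a non-central constant of motion, and we know of no interacting translation-invariant spin system for which it has been verified. Even asymptotic abelianness without a rate, for the Heisenberg model, was posed as a problem by Simon \cite[Problem~2C]{Sim84}. The general ergodic theorems of Ampelogiannis \& Doyon \cite{AD23} concern averages along almost every spacetime ray and do not give \eqref{eq:L1}. The question whether stability singles out thermal equilibrium has thus been left open for the usual models of statistical mechanics.
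\medskip

We answer this question. The starting point is the method by which Passegger \& Verch \cite{PV24} proved that thermal states of different inertial frames are disjoint. They decide a question about time evolutions by sending observables to spacelike infinity, where locality and primarity turn them into multiples of the identity. We use the same mechanism to find, inside the given system, arbitrarily many independent copies of its part at infinity. These copies serve as a heat bath. A Baire category argument makes stability uniform enough to apply to couplings with them. Stability under couplings among the copies then produces a temperature, and stability under couplings between the copies and the rest of the system transfers this temperature to $\omega$.

Two theorems result. The first needs no symmetry: a primary state with arbitrarily soft excitations at infinity is stable if and only if it is a KMS state (Theorem~\ref{thm:gapless}). The second needs no spectral assumption and determines all stable primary states that are invariant under a spatial translation, or under any other asymptotically abelian symmetry (Theorem~\ref{thm:hom}). For such states there is a sharp alternative. Either the response to perturbations is Lipschitz continuous, or a generic perturbation destroys all stationary states in the folium, at every non-zero coupling.
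\medskip

Section~\ref{sec:prelim} fixes the framework, and Section~\ref{sec:main} contains the two theorems and their proofs. The hypotheses and related work are discussed in Section~\ref{sec:disc}. Section~\ref{sec:appl} treats spin systems, quantum fields, ground states and coupled reservoirs, and Section~\ref{sec:concl} lists remaining questions. The easier implication, from equilibrium to stability, is proved in Appendix~\ref{app}.

\paragraph{Conventions} All C$^*$-algebras are unital, and $\Asa$ is the real Banach space of self-adjoint elements of $\A$. A KMS state has a finite parameter $\beta\in\R$, where $\beta=0$ means an invariant tracial state.

\section{Setting and preliminaries}\label{sec:prelim}

\subsection{Dynamics and energy transfer}

Let $\alpha$ be a strongly continuous one-parameter group of $^*$-automorphisms of a C$^*$-algebra $\A$, with generator $\delta$. For $f\in L^1(\R)$ put
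\[
\alpha_f(X)=\int f(t)\alpha_t(X)\dd t,\qquad \hat f(E)=\int f(t)\e^{itE}\dd t .
\]
The energy transfer of $X$ is its Arveson spectrum $\Sp X\subset\R$, see \cite[Sec.~3.2.3]{BR1}. One has $\Sp X^*=-\Sp X$ and $\Sp\alpha_f(X)\subset\operatorname{supp}\hat f\cap\Sp X$. For compact spectra, $\Sp XY\subset\Sp X+\Sp Y$, and $\alpha_f(X)=X$ if $\hat f=1$ near $\Sp X$. The elements with spectrum in a given closed set form a linear space.

Let $\omega$ be an $\alpha$-invariant state with GNS triple $(\pi,\mathcal H,\Omega)$, and let $\M=\pi(\A)''$. The Liouvillean $L$ is defined by $\e^{itL}\pi(X)\Omega=\pi(\alpha_t(X))\Omega$. Let $\mu_X$ be the spectral measure of $L$ in $\pi(X)\Omega$, and set $\nu_X(S)=\mu_{X^*}(-S)$. Both measures are supported in $\Sp X$, and
\begin{equation}\label{eq:munu}
\omega\big(\alpha_f(X)^*\alpha_f(X)\big)=\int|\hat f|^2\dd\mu_X,\qquad
\omega\big(\alpha_f(X)\alpha_f(X)^*\big)=\int|\hat f|^2\dd\nu_X .
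\end{equation}
By \cite[Prop.~5.3.14]{BR2}, $\omega$ is a $\beta$-KMS state if and only if
\begin{equation}\label{eq:kms}
\mathrm d\nu_X(E)=\e^{-\beta E}\dd\mu_X(E)\quad\text{for all }X\in\A .
\end{equation}
The following name will be convenient for the zero-temperature states that turn out to be stable.

\begin{definition}[Frozen state]
An invariant state $\omega$ is \emph{frozen} if there is $g>0$ such that the spectrum of $L$ or of $-L$ lies in $\{0\}\cup[g,\infty)$, and $\omega(X^*X)=\omega(XX^*)$ whenever $\Sp X\subset(-g,g)$.
\end{definition}

Thus a frozen state is a gapped ground or ceiling state that is tracial at zero energy. The second condition follows from the first if $\ker L=\mathbb C\Omega$.

\subsection{Perturbations and stability}

For $h\in\Asa$ let $\alpha^h$ be the dynamics generated by $\delta^h=\delta+i[h,\cdot\,]$, and let $\Sp^h$ denote the corresponding spectrum. By \cite[Sec.~5.4.1]{BR2}, $\alpha^h_t=\Gamma^h_t\alpha_t(\cdot)\Gamma_t^{h*}$, where the unitary cocycle $\Gamma^h$ solves $\partial_t\Gamma^h_t=i\Gamma^h_t\alpha_t(h)$ with $\Gamma^h_0=1$. Duhamel's formula gives
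\begin{equation}\label{eq:duh}
\|\alpha^{h+k}_t(A)-\alpha^h_t(A)\|\le\Big|\int_0^t\|[k,\alpha^h_s(A)]\|\dd s\Big|\le2|t|\,\|k\|\,\|A\| .
\end{equation}
For any state $\sigma$ define
\[
d_\sigma(h)=\min\{\|\psi-\sigma\| : \psi\text{ is an }\alpha^h\text{-invariant state}\}\in[0,2].
\]
The minimum exists by weak-$^*$ compactness. The function $d_\sigma$ is lower semicontinuous. Indeed, if $h_n\to h$, then every weak-$^*$ cluster point of $\alpha^{h_n}$-invariant states is $\alpha^h$-invariant by \eqref{eq:duh}, and the norm is weak-$^*$ lower semicontinuous.

\begin{definition}[Stability]\label{def:stable}
An $\alpha$-invariant state $\omega$ is \emph{stable} if $\lim_{\lambda\to0}d_\omega(\lambda h)=0$ for every $h\in\Asa$.
\end{definition}

This is the norm formulation of dynamical stability, cf.\ \cite[Sec.~V.3]{Haa96}. It asks for no rate and no uniformity in $h$. By the uniform boundedness principle it holds whenever the perturbed stationary states can be chosen to form a weak-$^*$ differentiable curve through $\omega$.

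\begin{proposition}[Equilibrium states are stable]\label{prop:conv}
If $\omega$ is a KMS state or a frozen state, then $d_\omega(h)\le C\|h\|$ for some constant $C$ and all $h\in\Asa$.
\end{proposition}

For KMS states this is due to Araki \cite{Ara73}. Details are given in Appendix~\ref{app}.

\subsection{Primarity and the system at infinity}

From now on $\omega$ is $\alpha$-invariant and \emph{primary}, that is, $\M$ is a factor. Its folium $\Fol(\omega)$ consists of the normal states of $\M$, regarded as states on $\A$. Let $z\in\A^{**}$ be the central support of $\pi$. A state $\psi$ is disjoint from $\omega$ if and only if $\psi(z)=0$. Otherwise its \emph{normal part} $\psi(z\,\cdot)/\psi(z)$ belongs to $\Fol(\omega)$. Every $\alpha^h_t$ is unitarily implemented in $\pi$ and therefore fixes $z$. So the normal part of an $\alpha^h$-invariant state is $\alpha^h$-invariant.

A bounded sequence $Y=(Y_n)$ in $\A$ is \emph{central} if $\|[Y_n,A]\|\to0$ for all $A\in\A$. Let $\B$ be the C$^*$-algebra of central sequences satisfying $\lim_{t\to0}\sup_n\|\alpha_t(Y_n)-Y_n\|=0$. The termwise action of $\alpha$ on $\B$ is strongly continuous. Fix a free ultrafilter $\U$ on $\N$ and define an invariant state on $\B$ by
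\[
\rho(Y)=\lim_{n\to\U}\omega(Y_n).
\]
We call $(\B,\alpha,\rho)$ the \emph{system at infinity}, and write $G\subset\R$ for the spectrum of its Liouvillean. The next lemma is the classical fact that drives the proof of \cite[Thm.~3.4]{PV24}.

\begin{lemma}[Independence at infinity]\label{lem:ind}
For $\varphi\in\Fol(\omega)$, $A\in\A$ and $Y\in\B$ one has $\lim_{n\to\U}\varphi(AY_n)=\varphi(A)\rho(Y)$.
\end{lemma}
\begin{proof}
The ultraweak limit of $\pi(Y_n)$ along $\U$ exists in $\M$ and commutes with $\pi(\A)$. By primarity it is a scalar, and its expectation in $\Omega$ is $\rho(Y)$.
\end{proof}

\begin{definition}[Homogeneous, gapless at infinity]
The state $\omega$ is \emph{homogeneous} if there are $^*$-automorphisms $\tau_n$ that commute with $\alpha$, preserve $\omega$, and satisfy $\|[\tau_n(A),B]\|\to0$ for all $A,B\in\A$.

It is \emph{gapless at infinity} if for each $\eps>0$ there are a compact set $K\subset(-\eps,\eps)\setminus\{0\}$ and a central sequence with $\Sp Y_n\subset K$ and $\liminf_n\omega(Y_n^*Y_n)>0$.
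\end{definition}

In the first case $A\mapsto(\tau_n(A))$ embeds $(\A,\alpha,\omega)$ into $(\B,\alpha,\rho)$. Hence $\omega$ is KMS, respectively frozen, if $\rho$ is. Since the ultrafilter was arbitrary, Lemma~\ref{lem:ind} also gives
\begin{equation}\label{eq:cluster}
\lim_{n\to\infty}\varphi\big(A\,\tau_n(B)\big)=\varphi(A)\omega(B)\quad\text{for all }\varphi\in\Fol(\omega).
\end{equation}
In the second case the sequences belong to $\B$, because $Y_n=\alpha_f(Y_n)$ with $f$ independent of $n$. Hence $0$ is not an isolated point of $G$.

\section{Stability and the KMS condition}\label{sec:main}

We first show that stability forces a balance between absorption and emission in processes that almost conserve energy. The two theorems are then deduced in Sections~\ref{sec:gapless} and~\ref{sec:hom}.

\subsection{Three lemmata on slow observables}

\begin{definition}[Balanced pair]
Let $k\in\Asa$, let $\varphi\in\Fol(\omega)$ be $\alpha^k$-invariant, and let $0<\eps<1$. The pair $(k,\varphi)$ is \emph{$\eps$-balanced} if there is $\gamma>0$ such that $|\varphi([B,C])|\le\eps$ for all self-adjoint contractions $B,C\in\A$ with $B\in\dom\delta$ and $\|\delta^k(B)\|\le\gamma$.
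\end{definition}

\begin{lemma}\label{lem:baire}
If $\omega$ is stable, then for each $\eps\in(0,1)$ there is an $\eps$-balanced pair with $\|k\|\le\eps$ and $\|\varphi-\omega\|\le\eps$.
\end{lemma}
\begin{proof}
Put $\eps'=\eps/7$. The sets $\{h: d_\omega(\lambda h)\le\eps'\text{ for all }0\le\lambda\le1/n\}$, $n\in\N$, are closed and cover $\Asa$. By Baire's theorem one of them contains a ball. Multiplying this ball by a small $\lambda>0$, we obtain $k$ with $\|k\|\le\eps$ and $r>0$ such that
\[
d_\omega(k+h)\le\eps'\quad\text{whenever }\|h\|\le r .
\]
Let $\psi_0$ be $\alpha^k$-invariant with $\|\psi_0-\omega\|\le\eps'$. Then $\psi_0(1-z)\le\eps'/2$, so its normal part $\varphi$ satisfies $\|\varphi-\omega\|\le2\eps'$.

Let $B,C$ be as in the definition, with $\gamma=r\eps'$. Choose an $\alpha^{k+rC}$-invariant state $\psi$ with $\|\psi-\omega\|\le\eps'$. Invariance gives $\psi(\delta^k(B))+ir\psi([C,B])=0$, hence $|\psi([B,C])|\le\eps'$. As $\|\psi-\varphi\|\le3\eps'$ and $\|[B,C]\|\le2$, it follows that $|\varphi([B,C])|\le7\eps'$.
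\end{proof}

The operator norms in this estimate are too crude for our purpose. Independent copies at infinity allow us to improve it. A \emph{packet} is a tensor $y=Y^1\otimes\dots\otimes Y^N$, of any length, of non-zero elements of $\B$ with compact spectra. We put $S(y)=\Sp Y^1+\dots+\Sp Y^N$, and write $\rho$ also for its tensor powers.

\begin{lemma}\label{lem:balance}
Let $(k,\varphi)$ be $\eps$-balanced. There is $\eta>0$ with the following property. If finitely many $x_j\in\A$ and packets $y_j$ satisfy $\Sp^kx_j+S(y_j)\subset(-\eta,\eta)$, then
\begin{equation}\label{eq:balance}
\Big|\sum_j\big(a_j\varphi(x_j^*x_j)-b_j\varphi(x_jx_j^*)\big)\Big|
\le18\,\eps^{1/3}\Big\|\sum_j\big(a_jx_j^*x_j+b_jx_jx_j^*\big)\Big\|,
\end{equation}
where $a_j=\rho(y_j^*y_j)$ and $b_j=\rho(y_jy_j^*)$.
\end{lemma}
\begin{proof}
\emph{Step 1: truncation.} Put $K=\eps^{-1/3}$, $T=2/\gamma$ and $\eta=1/(KT)$. We claim that every $Z=B+iC$ with $B,C\in\Asa$ and $\Sp^kZ\subset[-\eta,\eta]$ satisfies
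\begin{equation}\label{eq:four}
|\varphi(Z^*Z-ZZ^*)|\le14\,\eps^{1/3}\,\varphi(B^4+C^4)^{1/2}.
\end{equation}
Write $\|X\|_\varphi=\varphi(X^*X)^{1/2}$. For self-adjoint $X,X'$ we have $|\varphi([X,X'])|\le2\|X\|_\varphi\|X'\|_\varphi$. Since $Z^*Z-ZZ^*=2i[B,C]$, it suffices by scaling to show $|\varphi([B,C])|\le7/K$ when $\varphi(B^4+C^4)\le1$. In that case $\|B\|_\varphi,\|C\|_\varphi\le1$.

Let $B_K,C_K$ be obtained by applying the function $u\mapsto\max(-K,\min(u,K))$. It differs from $u$ by at most $u^2/K$, so $\|B-B_K\|_\varphi\le1/K$ and $\|C-C_K\|_\varphi\le1/K$. The average $M=T^{-1}\int_0^T\alpha^k_t\dd t$ is a contraction for $\|\cdot\|$ and for $\|\cdot\|_\varphi$. As $\Sp^kB\subset[-\eta,\eta]$, the spectral theorem gives $\|M(B)-B\|_\varphi\le\eta T=1/K$. Therefore $B'=M(B_K)$ obeys
\[
\|B'\|\le K,\quad\|\delta^k(B')\|\le2K/T=K\gamma,\quad\|B'\|_\varphi\le1,\quad\|B-B'\|_\varphi\le2/K .
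\]
The three terms of $[B,C]=[B-B',C]+[B',C-C_K]+[B',C_K]$ have expectations of modulus at most $4/K$, $2/K$ and $K^2\eps=1/K$. This proves \eqref{eq:four}.

\emph{Step 2: copies at infinity.} Let $\Phi=\varphi\otimes\rho^{\otimes N}$ on the minimal tensor product $\A\otimes\B^{\otimes N}$. Let $Z$ be a finite sum of tensors $x\otimes y$, where $y=Y^1\otimes\dots\otimes Y^N$ is a packet and $\Sp^kx+S(y)\subset(-\eta,\eta)$. We claim that \eqref{eq:four} holds for $Z$ with $\Phi$ in place of $\varphi$.

For each factor $Y$ choose $f$ such that $\hat f=1$ near $\Sp Y$ and $\hat f$ is supported in a small neighborhood of $\Sp Y$. Put $\tilde Y_n=\alpha^k_f(Y_n)$. Since $Y_n=\alpha_f(Y_n)$, centrality, \eqref{eq:duh} and dominated convergence give $\|\tilde Y_n-Y_n\|\to0$. Replace each tensor in $Z$ by the product $x\,\tilde Y^1_{n_1}\cdots\tilde Y^N_{n_N}\in\A$. If the neighborhoods are small enough, the resulting sum has $\alpha^k$-spectrum in $[-\eta,\eta]$ and so satisfies \eqref{eq:four}.

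Now let $n_N\to\U$, then $n_{N-1}\to\U$, and so on. At each stage the factors with the moving index asymptotically commute with all the others. In every monomial they can be collected, in their original order, on the right, where Lemma~\ref{lem:ind} applies. Hence the moments in \eqref{eq:four} converge to those of $Z$ in $\Phi$.

\emph{Step 3: random signs.} For each $j$ take $m$ copies of $y_j$, placing all copies of all packets in mutually disjoint sets of tensor factors. This gives elements $Z_p=m^{-1/2}x_j\otimes y_j$, indexed by pairs $p=(j,l)$ with $1\le l\le m$. Apply Step~2 to $Z=\sum_p\xi_pZ_p$, where the $\xi_p$ are independent symmetric signs, and take the expectation $\mathbb E$. By Jensen's inequality, the left side of \eqref{eq:balance} is at most
\begin{equation}\label{eq:jensen}
14\,\eps^{1/3}\big(\mathbb E\,\Phi(B^4+C^4)\big)^{1/2}.
\end{equation}
Let $B_p$ be the real part of $Z_p$. Then
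\[
\mathbb E\,B^4=\sum_pB_p^4+\sum_{p\ne q}\big(B_p^2B_q^2+B_pB_q^2B_p+B_pB_qB_pB_q\big).
\]
The first sum is $O(1/m)$ in norm. Put $v_p=(\mathrm{id}\otimes\rho)(B_p^2)\ge0$ and $V=\sum_pv_p\in\A$. Because different $Z_p$ occupy different copies of $\B$,
\[
\sum_{p\neq q}\Phi(B_p^2B_q^2)=\sum_{p\ne q}\varphi(v_pv_q)\le\|V\|^2,\qquad
\sum_{p\ne q}\Phi(B_pB_q^2B_p)\le\sum_p\Phi(B_pVB_p)\le\|V\|^2 .
\]
By the Cauchy-Schwarz inequality, $2|\Phi(B_pB_qB_pB_q)|\le\Phi(B_pB_q^2B_p)+\Phi(B_qB_p^2B_q)$. Thus $\mathbb E\,\Phi(B^4)\le3\|V\|^2+O(1/m)$.

Let $W$ be the sum on the right of \eqref{eq:balance}. From $2B_p^2\le Z_p^*Z_p+Z_pZ_p^*$ we get $2V\le W$. The same bounds hold for $C$, so $\mathbb E\,\Phi(B^4+C^4)\le\frac32\|W\|^2+O(1/m)$. Insert this in \eqref{eq:jensen} and let $m\to\infty$.
\end{proof}

The number $\eta$ does not depend on the length of the packets. This is what produces a temperature. Put $\eps_0=54^{-3}$.

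\begin{lemma}\label{lem:temp}
If there is an $\eps_0$-balanced pair, then $\rho$ is a KMS state or a frozen state.
\end{lemma}
\begin{proof}
With a single term and $x=1$, \eqref{eq:balance} reads $|a-b|\le(a+b)/3$, so $a\le2b$. That is,
\begin{equation}\label{eq:prod}
\prod_i\rho(Y^{i*}Y^i)\le2\prod_i\rho(Y^iY^{i*})\quad\text{if }\sum_i\Sp Y^i\subset(-\eta,\eta).
\end{equation}
Let $\Sigma\subset\R\times[-\infty,\infty]$ consist of the pairs $(E,s)$ for which there are $Y^{(m)}\in\B$, $m\in\N$, with spectra in $[E-\frac1m,E+\frac1m]$ and
\[
\log\frac{\rho(Y^{(m)*}Y^{(m)})}{\rho(Y^{(m)}Y^{(m)*})}\longrightarrow s ,
\]
where numerator and denominator do not both vanish. Taking adjoints shows $\Sigma=-\Sigma$. For $Y\in\B$, let $\mu_Y,\nu_Y$ be the measures associated with $\rho$. Then
\begin{equation}\label{eq:ae}
\Big(E,\ \log\frac{\mathrm d\mu_Y}{\mathrm d\nu_Y}(E)\Big)\in\Sigma\quad\text{for $(\mu_Y+\nu_Y)$-almost every }E,
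\end{equation}
where the derivative means the ratio of the densities with respect to $\mu_Y+\nu_Y$. To see this, use \eqref{eq:munu} with $|\hat f|^2$ a narrow bump that is symmetric about $E$ and decreases away from $E$. Such a bump is a superposition of indicator functions of intervals centered at $E$, so the differentiation theorem for measures applies.

Let $(E,s),(E',s')\in\Sigma$ with $s,s'>-\infty$, and let $p,q\ge0$ be integers. Using $p$ and $q$ copies of the defining elements in \eqref{eq:prod}, we find, with the convention $0\cdot\infty=0$,
\begin{equation}\label{eq:dioph}
|pE+qE'|<\eta\quad\Longrightarrow\quad ps+qs'\le\log2 .
\end{equation}
In particular, $(0,s)\in\Sigma$ implies $s=0$.

Suppose first that $\Sigma\subset\R^2$. By symmetry, \eqref{eq:dioph} then holds for all $p,q\in\Z$, and with $|ps+qs'|$ on the right. Let $E\ne0$. By Dirichlet's approximation theorem there are arbitrarily large $q$ for which some $p$ satisfies $|pE+qE'|<\eta$. The identity
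\[
ps+qs'=\frac sE(pE+qE')+q\Big(s'-\frac sE E'\Big)
\]
forces $s'=sE'/E$. So $\Sigma$ lies on a line $s=\beta E$, and \eqref{eq:ae} becomes the KMS condition \eqref{eq:kms}.

Otherwise $\Sigma$ contains a point $(E_0,\infty)$ with $E_0\neq0$. Reversing time if necessary, assume $E_0>0$. For any $E<0$ there are $p\ge1$ and $q\ge0$ with $|pE_0+qE|<\eta$. By \eqref{eq:dioph}, all points of $\Sigma$ with $E<0$ therefore have $s=-\infty$, and those with $E>0$ have $s=\infty$. By \eqref{eq:dioph} again, there are none with $0<|E|<\eta$. Now \eqref{eq:ae} shows that every $\mu_Y$ is carried by $\{0\}\cup[\eta,\infty)$ and agrees with $\nu_Y$ on $(-\eta,\eta)$. Hence $\rho$ is frozen.
\end{proof}

\subsection{States that are gapless at infinity}\label{sec:gapless}

Next we transfer the temperature from infinity to the whole system.

\begin{proposition}[Transfer of temperature]\label{prop:transfer}
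Let $\omega$ be stable. If $\rho$ is a $\beta$-KMS state and $G$ generates a dense subgroup of $\R$, then $\omega$ is a $\beta$-KMS state.
\end{proposition}
\begin{proof}
Fix $X\in\A$, and fix $f$ with $\hat f$ smooth and supported in $[-R,R]$. Fix also a Schwartz function $\chi$ such that $\hat\chi$ is supported in $[-1,1]$ and $\sum_{j\in\Z}|\hat\chi(E-j)|^2=1$. Constants below depend only on $X,f,\chi,\beta$.

Given $\eps$, take $(k,\varphi)$ from Lemma~\ref{lem:baire} and $\eta$ from Lemma~\ref{lem:balance}, and put $\theta=\min(\eps,\eta/3)$. Define
\[
x=\alpha^k_f(X),\qquad x_j=\int\chi(u)\e^{-iju}\alpha^k_{u/\theta}(x)\dd u .
\]
Thus $x_j$ arises from $x$ by the Fourier multiplier $\hat\chi(E/\theta-j)$. Its $\alpha^k$-spectrum lies within $\theta$ of $j\theta$, and only the indices with $|j\theta|\le R+1$ contribute. Up to a factor $2\pi$, the $x_j$ are the Fourier coefficients of the $2\pi$-periodization of $\chi(u)\alpha^k_{u/\theta}(x)$. That function is bounded in norm independently of $\theta$ and $k$. Bessel's inequality, applied in a faithful representation to the function and to its adjoint, gives
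\begin{equation}\label{eq:bessel}
\Big\|\sum_jx_j^*x_j\Big\|+\Big\|\sum_jx_jx_j^*\Big\|\le\mathrm{const}.
\end{equation}

The KMS condition implies $G=-G$, so finite sums of points of $G$ are dense in $\R$. Every neighborhood of a point of $G$ contains the spectrum of some $Y\in\B$ with $\rho(Y^*Y)>0$. Hence there are packets $y_j$ with $a_j>0$ and with $S(y_j)$ within $\theta$ of $-j\theta$. By \eqref{eq:kms} for $\rho$, we can normalize them so that
\[
b_j=1,\qquad|\log a_j+\beta j\theta|\le|\beta|\theta .
\]
Since $\Sp^kx_j+S(y_j)\subset[-2\theta,2\theta]$, Lemma~\ref{lem:balance} applies. The $a_j$ are uniformly bounded, so \eqref{eq:balance} and \eqref{eq:bessel} yield
\[
\sum_ja_j\varphi(x_j^*x_j)-\sum_j\varphi(x_jx_j^*)=O(\eps^{1/3}).
\]
We evaluate both sums by \eqref{eq:munu} for $(\alpha^k,\varphi)$. The second equals $\varphi(xx^*)$. In the first, $a_j=\e^{-\beta E}(1+O(\theta))$ for $E\in\Sp^kx_j$. Defining $f_\beta$ by $\hat f_\beta(E)=\e^{-\beta E/2}\hat f(E)$, we obtain
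\[
\varphi\big(\alpha^k_{f_\beta}(X)^*\alpha^k_{f_\beta}(X)\big)-\varphi\big(\alpha^k_f(X)\alpha^k_f(X)^*\big)=O(\eps^{1/3}).
\]
As $\eps\to0$, we have $k\to0$ and $\varphi\to\omega$ in norm. By \eqref{eq:duh}, the limit is the identity $\int|\hat f|^2\e^{-\beta E}\dd\mu_X=\int|\hat f|^2\dd\nu_X$ for the measures associated with $\omega$. As $f$ and $X$ were arbitrary, this is \eqref{eq:kms}.
\end{proof}

\begin{theorem}[Stability without symmetry]\label{thm:gapless}
A primary stationary state that is gapless at infinity is stable if and only if it is a KMS state.
\end{theorem}
\begin{proof}
KMS states are stable by Proposition~\ref{prop:conv}. If $\omega$ is stable, then $\rho$ is KMS or frozen by Lemmata~\ref{lem:baire} and~\ref{lem:temp}. Since $0$ is not isolated in $G$, the state $\rho$ is not frozen and $G$ generates a dense subgroup. Apply Proposition~\ref{prop:transfer}.
\end{proof}

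\subsection{Homogeneous states and generic disjointness}\label{sec:hom}

\begin{theorem}[Stability of homogeneous states]\label{thm:hom}
For a primary, stationary, homogeneous state $\omega$ the following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\omega$ is stable.
\item $\omega$ is a KMS state or a frozen state.
\item $d_\omega(h)\le C\|h\|$ for some $C$ and all $h\in\Asa$.
\end{enumerate}
If these conditions fail, then $\{h:d_\omega(h)>2-\eps\}$ is open and dense in $\Asa$ for every $\eps>0$. If moreover $\mathcal H$ is separable, there is a dense $G_\delta$ set of $h\in\Asa$ such that, for every $\lambda\ne0$, all $\alpha^{\lambda h}$-invariant states are disjoint from $\omega$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:conv}, (b) implies (c), and clearly (c) implies (a). Suppose that (b) fails. We shall show that for every $\sigma\in\Fol(\omega)$ and $m\in\N$ the set
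\[
\mathcal O_m=\{h\in\Asa: d_\sigma(\lambda h)>2-5/m\ \text{ whenever }1/m\le|\lambda|\le m\}
\]
is dense. It is open, because $d_\sigma$ is lower semicontinuous and $\lambda$ ranges over a compact set. By Baire's theorem, $d_\sigma(\lambda h)=2$ then holds for all $\lambda\neq0$ and all $h$ in a dense $G_\delta$ set.

This implies all assertions. The choice $\sigma=\omega$ shows that (a) fails and gives the statement on $d_\omega$. If $\mathcal H$ is separable, choose $\sigma$ faithful on $\M$. Every normal state has distance less than $2$ from such a $\sigma$. So no $\alpha^{\lambda h}$-invariant state has a normal part.

\emph{A slow observable that moves the state.} Since $\omega$ is homogeneous, $\rho$ is neither KMS nor frozen. By Lemma~\ref{lem:temp}, the pair $(0,\omega)$ is not $\eps_0$-balanced. For every $\gamma>0$ there are thus self-adjoint contractions $B,C$ with
\begin{equation}\label{eq:BC}
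\|\delta(B)\|\le\gamma,\qquad\omega(i[B,C])\ge\eps_0 .
\end{equation}
Fix $h_0\in\Asa$ and $\theta>0$. We look for a point of $\mathcal O_m$ within $\theta$ of $h_0$. Put $s_0=\eps_0/(8m)$ and $u=\eps_0s_0/4$. Choose an integer $N\ge2m/u^2$, then $\gamma$ with $\gamma Nm/\theta\le(2N)^{-1/2}$, and then $B,C$ as in \eqref{eq:BC}.

The function $F(s)=\omega(\e^{isB}C\e^{-isB})$ satisfies $F'(0)\ge\eps_0$ and $|F''|\le4$, so $F'\ge\eps_0/2$ on $[0,ms_0]$. Hence the open intervals $I_l$ of radius $u$ about $F(ls_0)$, $1\le l\le m$, are disjoint.

For $1/m\le|\lambda|\le m$ put $a=\lambda\theta/N$ and $t_l=ls_0/a$, so that $|at_l|\le1$ and $|t_l|\le Nm/\theta$. The equation for the cocycle gives $\|\Gamma^{aB}_t-\e^{iatB}\|\le|a|t^2\gamma/2$. Invariance of $\omega$ and the identity $\alpha_{-t}(\Gamma_t)=\Gamma_{-t}^*$ give $\omega(\alpha^{aB}_t(C))=\omega((\Gamma^{aB}_{-t})^*C\,\Gamma^{aB}_{-t})$. Therefore
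\begin{equation}\label{eq:one}
\big|\omega(\alpha^{aB}_{t_l}(C))-F(ls_0)\big|\le|a|t_l^2\gamma\le(2N)^{-1/2}.
\end{equation}

\emph{Amplification by distant copies.} Define
\[
h=h_0+\frac\theta N\sum_{i=1}^N\tau_{n_i}(B),\qquad\bar C=\frac1N\sum_{i=1}^N\tau_{n_i}(C).
\]
Then $\|h-h_0\|\le\theta$. We choose $n_1,\dots,n_N$ successively large. The elements $\alpha^{aB}_t(C)$, with $\lambda$ as above and $|t|\le Nm/\theta$, form a compact set. Their images under $\tau_{n_i}$ therefore commute, uniformly and up to an arbitrarily small error, with $h_0$ and with $\tau_{n_j}(B)$ for $j\ne i$. By \eqref{eq:duh}, $\alpha^{\lambda h}_{t_l}(\bar C)$ is then arbitrarily close in norm to
\[
\frac1N\sum_{i=1}^N\tau_{n_i}\big(\alpha^{aB}_{t_l}(C)\big).
\]
By \eqref{eq:cluster}, this average has mean $\omega(\alpha^{aB}_{t_l}(C))$ and variance at most $1/N$ in the state $\sigma$, again up to uniformly small errors. Put $\sigma_l=\sigma\circ\alpha^{\lambda h}_{t_l}$. Using \eqref{eq:one}, we can thus arrange that
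\[
\sigma_l\big((\bar C-F(ls_0))^2\big)\le2/N\quad\text{for all }l\text{ and }\lambda .
\]
By Chebyshev's inequality, the distribution of $\bar C$ in $\sigma_l$ gives mass at least $1-1/m$ to $I_l$.

Let $\psi$ be $\alpha^{\lambda h}$-invariant. Its distribution of $\bar C$ gives mass at most $1/m$ to one of the disjoint intervals $I_l$. For that $l$, invariance yields
\[
\|\psi-\sigma\|=\|\psi-\sigma_l\|\ge2(1-2/m).
\]
Hence $h\in\mathcal O_m$.
\end{proof}

\section{Stability: Discussion and related work}\label{sec:disc}

\subsection{Comments on the hypotheses}

\begin{itemize}[leftmargin=*]
\item Primarity cannot be dropped, since a mixture of two KMS states at different temperatures is stable. Some form of infinite extension is also needed. In finite dimensions any density matrix $f(H)$ is stable: take $f$ constant near each eigenvalue of the Hamiltonian $H$, and consider $f(H+\lambda h)$.

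\item Definition~\ref{def:stable} admits all $h\in\Asa$. For a homogeneous primary state of a spin system it is equivalent, by Theorem~\ref{thm:hom}, to require that $d_\omega(h)\to0$ as $\|h\|\to0$ within the strictly local perturbations.

\item Testing each strictly local $h$ separately is not enough. Consider independent three-level spins with energies $0,1,\sqrt2$, all in the same faithful diagonal state that is not of Gibbs form. In a finite region the energy determines the occupation numbers, so the local density matrix is a function of the local Hamiltonian. By the first comment, $d_\omega(\lambda h)\to0$ for every strictly local $h$. Yet $\omega$ is neither KMS nor frozen.

\item Neither theorem assumes mixing in time, transport or continuous spectrum. For example, take independent two-level spins whose level spacings are dense in $[0,1]$. Sequences of spin flips show that every stationary state is gapless at infinity. So even here the stable primary states are precisely the primary KMS states.
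\end{itemize}

\subsection{Comparison with earlier results}

In \cite{HKT74,BK76,HT77,BKR78}, independent subsystems are produced by large time translations, and \eqref{eq:L1} is used both to derive the integral identity and to exploit it. An analogous approach to classical systems is found in \cite{AGGL76}. Under \eqref{eq:L1} those results need only perturbations from a dense subalgebra, so in that respect they ask less than we do. The third comment above shows that this economy is impossible for general dynamics. Theorem~\ref{thm:hom} also applies with $\tau_n=\alpha_{t_n}$. Thus asymptotic abelianness along one sequence of times suffices, without any rate.

Deriving a temperature from many independent copies is an old idea. Pusz \& Woronowicz \cite{PW78} obtained the KMS condition from complete passivity, and from passivity together with clustering under a symmetry group. Lenard \cite{Len78} gave a related argument for finite systems. The arithmetic in Lemma~\ref{lem:temp} is of this kind. Passivity, however, postulates a form of the second law, whereas stability does not refer to work at all. Characterizations of equilibrium through contact with auxiliary systems appear in \cite{KFGV77,FGV86,BCKMW25}. Here no auxiliary system is supplied, and every perturbation is an observable of the system itself.

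Step~3 of Lemma~\ref{lem:balance} uses fluctuation operators as in \cite{GVV89}, together with the fourth-moment computation behind the non-commutative Khintchine inequality \cite{LP86}. The use of Baire category to exclude stationary states is in the spirit of \cite{Sim95}. Finally, \cite{PV24} compares two given states that are mixing for commuting time evolutions, and does not address the characterization of equilibrium. What we take from it is the route to disjointness through spacelike locality and primarity.

\section{Applications to spin systems and fields}\label{sec:appl}

Let $\A$ be the quasi-local algebra of a quantum spin system on $\Z^d$, $d\ge1$, with translations $\tau_x$. Let $\alpha$ be any strongly continuous dynamics commuting with them. This includes all translation-invariant finite-range interactions, in particular the Heisenberg models in every dimension.

\begin{corollary}[Quantum spin systems]
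Let $\omega$ be a primary stationary state.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\omega$ is invariant under at least one non-zero translation, then all conclusions of Theorem~\ref{thm:hom} hold.
\item If $\omega$ is stable, with no spatial invariance assumed, then either $\omega$ is a KMS state, or all weak-$^*$ limit points of $\omega\circ\tau_x$ as $|x|\to\infty$ are frozen.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), the powers of the translation show that $\omega$ is homogeneous.

For (ii), $\rho$ is KMS or frozen by Lemmata~\ref{lem:baire} and~\ref{lem:temp}. Every limit point $\omega'=\lim_n\omega\circ\tau_{x_n}$ is the restriction of $\rho$ along the embedding $A\mapsto(\tau_{x_n}(A))$. This settles the frozen case. Let $\rho$ be $\beta$-KMS. By Proposition~\ref{prop:transfer} we may assume $G\subset(2\pi/T)\Z$ for some $T>0$.

Fix a limit point $\omega'$. It is a KMS state on a simple algebra, hence faithful. The condition on $G$ gives $\|\alpha_T(A)-A\|_{\omega'}=0$, so $\alpha_T=\mathrm{id}$. If $Z=B+iC$ is $\alpha$-invariant, with $B,C\in\Asa$, then every $\alpha^{\lambda C}$-invariant state with $\lambda\ne0$ vanishes on $[C,B]$. Stability therefore gives $\omega(Z^*Z)=\omega(ZZ^*)$. Apply this to $Z=X\tau_{x_n}(X^*)$, where $X\neq0$ and $\alpha_t(X)=\e^{itE}X$. By Lemma~\ref{lem:ind},
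\[
\omega(X^*X)\,\omega'(XX^*)=\omega(XX^*)\,\omega'(X^*X).
\]
As $\omega'$ is faithful and $\beta$-KMS, $\omega(XX^*)=\e^{-\beta E}\omega(X^*X)$. Applied to the Fourier components of an arbitrary element, this is \eqref{eq:kms}.
\end{proof}

The proof of (i) uses only locality. It applies equally to the quasi-local algebra of a local, translation-covariant quantum field theory on which the time translations act strongly continuously, for states with separable GNS space. It also applies to the gauge-invariant observables of a spin or fermion system, whose KMS states include those with a chemical potential.

At zero temperature we obtain a general version of Anderson's orthogonality catastrophe \cite{And67}.

\begin{corollary}[Ground states]
Let $\omega$ be a pure translation-invariant ground state of a spin system, with GNS Hamiltonian $H=L$. Then $\omega$ is stable if and only if $0$ is a simple isolated eigenvalue of $H$. Otherwise, for a dense $G_\delta$ set of $h\in\Asa$, the operator $H+\lambda\pi(h)$ has no eigenvalue for any $\lambda\neq0$.
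\end{corollary}
\begin{proof}
Here $\M$ consists of all bounded operators, so $\Omega$ is not separating and $\omega$ is not KMS. If $0$ is simple and isolated, then $\omega$ is frozen. Conversely, if $\omega$ is frozen, then $0$ is isolated, and by Appendix~\ref{app} the vector $\Omega$ defines a trace on the bounded operators on $\ker H$. This forces $\dim\ker H=1$. Finally, an eigenvector of $H+\lambda\pi(h)$ defines an $\alpha^{\lambda h}$-invariant state in $\Fol(\omega)$. Apply Theorem~\ref{thm:hom}.
\end{proof}

\begin{corollary}[Two interacting reservoirs]
For $i=1,2$, let $\omega_i$ be a primary translation-invariant $\beta_i$-KMS state of a spin system $\A_i$ with non-trivial translation-invariant dynamics. Suppose that $\beta_1\ne\beta_2$. For a dense $G_\delta$ set of self-adjoint couplings $V\in\A_1\otimes\A_2$ and all $\lambda\ne0$, every stationary state of the system coupled by $\lambda V$ is disjoint from $\omega_1\otimes\omega_2$.
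\end{corollary}
\begin{proof}
The product state is primary and homogeneous. Each factor has a non-zero Liouvillean with symmetric spectrum, so the product is not frozen. By \eqref{eq:kms}, each $\omega_i$ has only one KMS parameter, so the product is not KMS. Apply Theorem~\ref{thm:hom}.
\end{proof}

Jak\v{s}i\'c \& Pillet \cite{JP07} used the stability theory of \cite{HKT74} to study generic positivity of entropy production under scattering hypotheses. The corollary needs no such hypotheses, but it asserts disjointness rather than a positive production rate.

\section{Conclusions and outlook}\label{sec:concl}

For homogeneous pure phases, stability under inner perturbations characterizes thermal equilibrium, together with the frozen states at zero temperature. For pure phases that are gapless at infinity, homogeneity can be dropped. Locality in space does the work that was previously assigned to asymptotic abelianness in time.

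The destabilizing perturbations that we construct involve many distant regions, and we do not control how fast their tails decay. It would be interesting to find verifiable conditions on an interacting model under which a single strictly local perturbation destabilizes a given non-thermal state at all small couplings. We have also not treated those variants of stability in which the perturbed states are only required to approach $\omega$ in the weak-$^*$ topology and may lie outside its folium.

\appendix
\section{Stability of KMS states and frozen states}\label{app}

We prove Proposition~\ref{prop:conv}. Since $d_\omega\le2$, it is enough to consider small $\|h\|$. We omit $\pi$ from the notation.

An invariant trace is invariant under every $\alpha^h$. If $\omega$ is $\beta$-KMS with $\beta\neq0$, then by \cite{Ara73} and \cite[Thm.~5.4.4, Cor.~5.4.5]{BR2} there is a vector $\Omega^h$ with $\|\Omega^h-\Omega\|\le\e^{|\beta|\|h\|/2}-1$ whose normalization defines a $\beta$-KMS state for $\alpha^h$. This gives the required bound.

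Let $\omega$ be frozen. Reversing time if necessary, assume $L\ge0$. Then $\e^{itL}\in\M$ by \cite[Prop.~5.3.19]{BR2}, so the projection $P$ onto $\ker L$ lies in $\M$. Choose $\hat f$ with compact support in $(-g,g)$ and $\hat f(0)=1$. The trace condition for $\alpha_f(X)$ reads $\|PX\Omega\|=\|PX^*\Omega\|$. By Kaplansky's density theorem this extends from $\A$ to $\M$. Hence $\Omega$ defines a tracial state on $P\M P$.

Let $\|h\|\le g/8$, and let $P_h\in\M$ be the spectral projection of $L+h$ for $[-g/2,g/2]$. Integrating the resolvent identity over the circle of radius $g/2$ gives $\|P_h-P\|\le3\|h\|/g<1$. So there is a unitary $U\in\M$ with $UPU^*=P_h$ and $\|U-1\|\le2\|P_h-P\|$. The state $\psi=\langle U\Omega,\cdot\,U\Omega\rangle$ then satisfies $\|\psi-\omega\|\le12\|h\|/g$. The element $w_t=U^*\e^{-it(L+h)}UP$ is unitary in $P\M P$, and the trace property yields
\[
\psi(\alpha^h_t(A))=\langle\Omega,w_t^*\,PU^*AUP\,w_t\Omega\rangle=\psi(A).
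\]
Thus $\psi$ is $\alpha^h$-invariant, which completes the proof.

\begin{thebibliography}{BCKMW25}\footnotesize

\bibitem[AGGL76]{AGGL76} M.~Aizenman, G.~Gallavotti, S.~Goldstein, and J.~L. Lebowitz, Stability and equilibrium states of infinite classical systems, \emph{Commun. Math. Phys.} \textbf{48} (1976), 1--14.

\bibitem[AD23]{AD23} D.~Ampelogiannis and B.~Doyon, Almost everywhere ergodicity in quantum lattice models, \emph{Commun. Math. Phys.} \textbf{404} (2023), arXiv:2112.12730.

\bibitem[And67]{And67} P.~W. Anderson, Infrared catastrophe in Fermi gases with local scattering potentials, \emph{Phys. Rev. Lett.} \textbf{18} (1967), 1049--1051.

\bibitem[Ara73]{Ara73} H.~Araki, Relative Hamiltonian for faithful normal states of a von Neumann algebra, \emph{Publ. RIMS Kyoto Univ.} \textbf{9} (1973), 165--209.

\bibitem[BCKMW25]{BCKMW25} V.~Blakaj, M.~C. Caro, A.~Kouraich, D.~Malz, and M.~M. Wolf, Gibbs state postulate from dynamical stability -- Redundancy of the zeroth law, preprint, 2025.

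\bibitem[BK76]{BK76} O.~Bratteli and D.~Kastler, Relaxing the clustering condition in the derivation of the KMS property, \emph{Commun. Math. Phys.} \textbf{46} (1976), 37--42.

\bibitem[BKR78]{BKR78} O.~Bratteli, A.~Kishimoto, and D.~W. Robinson, Stability properties and the KMS condition, \emph{Commun. Math. Phys.} \textbf{61} (1978), 209--238.

\bibitem[BR87]{BR1} O.~Bratteli and D.~W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 1}, 2nd ed., Springer, 1987.

\bibitem[BR97]{BR2} O.~Bratteli and D.~W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem[FGV86]{FGV86} A.~Frigerio, V.~Gorini, and M.~Verri, The zeroth law of thermodynamics, \emph{Physica A} \textbf{137} (1986), 573--602.

\bibitem[GVV89]{GVV89} D.~Goderis, A.~Verbeure, and P.~Vets, Non-commutative central limits, \emph{Probab. Theory Related Fields} \textbf{82} (1989), 527--544.

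\bibitem[Haa96]{Haa96} R.~Haag, \emph{Local Quantum Physics}, 2nd ed., Springer, 1996.

\bibitem[HHW67]{HHW67} R.~Haag, N.~M. Hugenholtz, and M.~Winnink, On the equilibrium states in quantum statistical mechanics, \emph{Commun. Math. Phys.} \textbf{5} (1967), 215--236.

\bibitem[HKT74]{HKT74} R.~Haag, D.~Kastler, and E.~B. Trych-Pohlmeyer, Stability and equilibrium states, \emph{Commun. Math. Phys.} \textbf{38} (1974), 173--193.

\bibitem[HT77]{HT77} R.~Haag and E.~B. Trych-Pohlmeyer, Stability properties of equilibrium states, \emph{Commun. Math. Phys.} \textbf{56} (1977), 213--224.

\bibitem[JP07]{JP07} V.~Jak\v{s}i\'c and C.-A. Pillet, On the strict positivity of entropy production, \emph{Contemp. Math.} \textbf{447} (2007), 153--163.

\bibitem[KFGV77]{KFGV77} A.~Kossakowski, A.~Frigerio, V.~Gorini, and M.~Verri, Quantum detailed balance and KMS condition, \emph{Commun. Math. Phys.} \textbf{57} (1977), 97--110.

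\bibitem[Len78]{Len78} A.~Lenard, Thermodynamical proof of the Gibbs formula for elementary quantum systems, \emph{J. Stat. Phys.} \textbf{19} (1978), 575--586.

\bibitem[LP86]{LP86} F.~Lust-Piquard, In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$, \emph{C. R. Acad. Sci. Paris S\'er. I} \textbf{303} (1986), 289--292.

\bibitem[PV24]{PV24} A.~G. Passegger and R.~Verch, Disjointness of inertial KMS states and the role of Lorentz symmetry in thermalization, arXiv:2402.14794, 2024.

\bibitem[PW78]{PW78} W.~Pusz and S.~L. Woronowicz, Passive states and KMS states for general quantum systems, \emph{Commun. Math. Phys.} \textbf{58} (1978), 273--290.

\bibitem[Sim84]{Sim84} B.~Simon, Fifteen problems in mathematical physics, in \emph{Perspectives in Mathematics}, Birkh\"auser, 1984, pp.~423--454.

\bibitem[Sim95]{Sim95} B.~Simon, Operators with singular continuous spectrum: I. General operators, \emph{Ann. of Math.} \textbf{141} (1995), 131--145.

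\end{thebibliography}
\end{document}
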